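# Thick subcategories and generation time in the Fukaya category of a closed surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all thick subcategories of the split-closed derived Fukaya category of a closed surface of genus $g\ge2$, in terms of subsurfaces and decorated multicurves. In particular, an object split-generates exactly when its curves fill the surface. We also show that the Rouquier dimension is $1$, and that the Orlov spectrum is finite, with maximum of order $g$.

## 1. Results

Let $\Sigma=\Gamma\backslash\mathbb H$ be a closed oriented hyperbolic surface of genus $g\ge2$. Let $k$ be a field and $R=k[t^{\pm1}]$. Let $\mathcal D$ be the split-closed derived category of the $\mathbb Z/2$-graded balanced Fukaya category of $\Sigma$ over $k$. For $k=\mathbb C$, this is the category for which Seidel [Se1] and Efimov [Ef] proved homological mirror symmetry.

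Closed geodesics are always primitive, and they may have self-intersections. We fix an orientation on each. A finite-dimensional $R$-module $E$ is a local system on a closed geodesic $\gamma$, and so gives an object $(\gamma,E)$ of $\mathcal D$.

For an object or collection of objects $G$, let $\langle G\rangle_1$ consist of the summands of finite sums of shifts of $G$. Let $\langle G\rangle_{n+1}$ consist of the summands of cones of morphisms between objects of $\langle G\rangle_n$ and $\langle G\rangle_1$. The *generation time* of $G$ is the least $n$ with $\langle G\rangle_{n+1}=\mathcal D$. The finite generation times of objects form the *Orlov spectrum*. Its minimum is the *Rouquier dimension* and its supremum is the *ultimate dimension* [Ro, Or, BFK].

### Previous work

* Seidel [Se1, Lemmas 6.4, 6.5] gave sufficient conditions for simple curves to split-generate, in terms of relations among Dehn twists. These are the generation step in [Se1, Ef].
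* Ballard, Favero and Katzarkov [BFK] used such relations to bound the generation times of particular generators. They proved that the ultimate dimension is at least $4g$ (for $k=\mathbb C$), and that the Orlov spectrum of an elliptic curve is $\{1,2,3,4\}$.
* Haiden, Katzarkov and Kontsevich [HKK] classified objects for graded surfaces with boundary. For closed surfaces, Auroux and Smith [AS] treated spherical objects with nonzero Chern character. Pascaleff and Sibilla [PS, Cor. 6.18] then proved that every object is geometric.
* Wu and Zhang [WZ] computed the derived Picard group over the Novikov field.

To my knowledge, the thick subcategories, the Rouquier dimension, and the finiteness of the ultimate dimension were all unknown for $g\geq 2$.

### New results

A *geodesic domain* is a union of components of the complement of finitely many disjoint simple closed geodesics. We allow $\emptyset$ and $\Sigma$. A finite set of closed geodesics *fills* if its complement is a union of discs.

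**Theorem 1.** *Thick subcategories of $\mathcal D$ are in bijection with triples $(\Omega,S,P)$, where*

* *$\Omega$ is a geodesic domain;*
* *$S$ is a set of pairwise disjoint simple closed geodesics in $\Sigma\setminus\Omega$;*
* *$P$ assigns to each $c\in S$ a nonempty set $P_c$ of maximal ideals of $R$.*

*The subcategory $\mathcal T(\Omega,S,P)$ consists of the finite sums of shifts of objects $(\gamma,E)$ such that either $\gamma\subset\Omega$, or $\gamma\in S$ and $E$ is supported in $P_\gamma$.*

*In particular, nonzero objects $(\gamma_1,E_1),\dots,(\gamma_n,E_n)$ split-generate $\mathcal D$ if and only if the $\gamma_i$ fill.*

**Theorem 2.** *The Rouquier dimension of $\mathcal D$ is $1$.*

**Theorem 3.** *If $k$ is algebraically closed, every split-generator of $\mathcal D$ has generation time less than $2^{25}g$.*

By the lower bound of [BFK], linear growth in Theorem 3 is optimal. The constant is surely not, and I do not settle the expectation in [BFK] that the spectrum has no gaps.

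For $k=\mathbb C$, the category $\mathcal D$ is equivalent to each of the following:

* the split-closed category of $\mathbb Z/(2g+1)$-equivariant matrix factorizations of $-z_1z_2z_3+\sum z_i^{2g+1}$ [Se1, Ef];
* the zero-eigenvalue summand of the split-closed Fukaya category of a smooth intersection of two quadrics in $\mathbb P^{2g+1}$ [Sm, Thm. 1.1].

Theorems 1–3 therefore hold for these categories too. By contrast, the singularity category of a local isolated hypersurface singularity, with no group action, has no nontrivial thick subcategories [Ta].

### Method

The proofs need a way to read off the curves in a given twisted complex. Regard $R$ as a local system of infinite rank, and put
$$\mathcal H_\gamma(X)=\operatorname{Hom}^*(X,(\gamma,R)),\qquad T_\gamma(X)=\text{the torsion submodule of }\mathcal H_\gamma(X).$$

**Theorem 4.** *For $X\in\mathcal D$, only finitely many $T_\gamma(X)$ are nonzero, and*
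$$X\cong\bigoplus_\gamma\ (\gamma,T^1_\gamma(X))\oplus(\gamma,T^0_\gamma(X))[1].$$

The existence of geometric representatives is due to [PS]. Theorem 4 adds a canonical form, valid over any field, and the formula for the local systems on which our arguments depend. Its proof is independent of [PS].

We attach to a twisted complex a rank function on boxes of geodesics in $\mathbb H$. This is inspired by rectangle measures in persistent homology [CSGO] and by geodesic currents [Bo]. We show that its support is discrete, and therefore consists of lifts of closed geodesics. Two explicit constructions of twisted complexes, *chains* and *zigzags*, then give Theorems 1–3.

## 2. Conventions

### 2.1. Floer theory

Use the hyperbolic area form, and balance with the Levi-Civita connection. A curve is then balanced when its total geodesic curvature is zero. Closed geodesics and their Hamiltonian images are balanced and have embedded lifts to $\mathbb H$. The construction of [Se1, §§6–7] applies to them; see [Ab] and [AS, §2] for immersed curves. We use trivial spin structures, since the other choice only changes the sign of the monodromy.

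We define $\mathcal D$ to be split-generated by all the $(\gamma,E)$. Theorem 1 shows that simple curves suffice, so this agrees with [Se1, Ef]. We use the following standard facts [Se1; Se2, §§12–13].

**(F1)** Hamiltonian isotopic curves give isomorphic objects, and reversing the orientation is the shift. For a sequence of curves in general position,
$$CF(L_0,L_1)=\bigoplus_{x\in L_0\cap L_1}\operatorname{Hom}(E_{0,x},E_{1,x}),$$
where $x$ is odd when the tangent vectors of $L_0,L_1$ form a positive basis.

The coefficient of $x_0$ in $\mu^d(x_d,\dots,x_1)$ counts immersed polygons with convex corners, weighted by parallel transport. Their sides lie on $L_0,\dots,L_d$ in counterclockwise order. Each $L_i$ with $i\ge1$ that is oriented against the boundary contributes a sign $(-1)^{|x_i|}$. If $L_d$ is so oriented, there is a further sign $(-1)^{|x_0|}$.

**(F2)** The Yoneda module of $(\gamma,E)$ is defined for every $R$-module $E$, and is an exact functor of $E$. So short exact sequences of $R$-modules give exact triangles.

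**(F3)** (Poincaré duality.) Let $Y=(\gamma,E)$ with $\dim E<\infty$, and let $X\in \mathcal D$. There is a trace on $\operatorname{Hom}^1(Y,Y)$ making composition a perfect pairing between $\operatorname{Hom}^*(X,Y)$ and $\operatorname{Hom}^{1-*}(Y,X)$.

The category $\mathcal D$ is Hom-finite and idempotent complete, hence Krull–Schmidt. Let $i(\beta,\gamma)$ be the number of $\Gamma$-orbits of ordered pairs of crossing lifts of $\beta$ and $\gamma$.

**Lemma 2.1.** *The module $\mathcal H_\gamma(\beta,E)$ is the direct sum of a free module of rank $i(\beta,\gamma)\dim E$ and, if $\beta=\gamma$, a copy of $E$ in odd degree. Consequently*
$$\dim\operatorname{Hom}^*((\beta,E),(\gamma,E'))=i(\beta,\gamma)\dim E\dim E'+2\delta_{\beta\gamma}\dim\operatorname{Hom}_R(E,E').\tag{1}$$
*The last term is divided equally between the two parities.*

*Proof.* Perturb $\beta$ by a small Hamiltonian that is Morse along it, and fix a lift $\ell$ of $\gamma$. The Floer complex splits according to the lifts of $\beta$. A lift crossing $\ell$ contributes one intersection point and no differential, and $t$ permutes these lifts freely. If $\beta=\gamma$, the lift close to $\ell$ contributes the Morse complex computing $\operatorname{Ext}^*_R(E,R)$. This is isomorphic to $E$ in degree one. Tensoring the complex with $E'$ gives (1). ∎

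Throughout, $p$ denotes a prime of $R$. We will use the exact sequences
$$0\to R/p^n\to R/p^{n-j}\oplus R/p^{n+j}\to R/p^n\to0\qquad(0\le j\le n).\tag{2}$$
They show that a thick subcategory containing $(\gamma,R/p^n)$ for one $n\geq1$ contains it for all $n$. They also show that $(\gamma,R/p)\in\langle(\gamma,R/p^n)\rangle_2$.

### 2.2. Geodesics in the plane

An oriented geodesic of $\mathbb H$ is a pair $(a,b)$ of distinct points of $\partial\mathbb H$. Let $\mathcal G$ be the space of these pairs.

An *axis* is a lift of a closed geodesic, with either orientation. Axes sharing an endpoint coincide as lines. The axes of closed geodesics of bounded length form a closed discrete subset of $\mathcal G$.

Write $(a,b)\prec(a',b')$ if $a,a',b,b'$ are distinct and in counterclockwise order. Equivalently, the two geodesics cross, and the crossing is odd as a morphism from the first to the second. On a product of two disjoint arcs, $\prec$ is the strict product order.

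The following elementary facts depend only on the order of the endpoints. They remain true for small perturbations of geodesics.

**(P1)** If $\ell_1\prec\ell_2\prec\ell_3$ and $\ell_1\prec\ell_3$, and the lines are not concurrent, they bound exactly one triangle. Its sides, counterclockwise, are $\ell_3,\ell_2,\ell_1$.

**(P2)** Suppose $\ell_0,\dots,\ell_d$, with $d\ge3$, cut off arcs that cover $\partial\mathbb H$ in counterclockwise order, each arc meeting only its two neighbours. Then there is exactly one polygon with sides $\ell_0,\dots,\ell_d$ in counterclockwise order.

## 3. The support of a twisted complex

### 3.1. Testing against geodesics

Fix a twisted complex $X$. By (F1), we may write
$$X=\Big(\bigoplus_{i=1}^N(L_i,E_i),\ \delta\Big),\qquad \delta_{ij}\in CF^1(L_i,L_j)\quad(i<j),$$
where the $L_i$ are small Hamiltonian perturbations of closed geodesics, in general position.

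Their preimage $\mathcal A\subset\mathbb H$ is a locally finite graph, whose vertices are the multiple points. By Baire's theorem, we may assume that every axis is transverse to $\mathcal A$ and misses its vertices. In particular, no $L_i$ is a geodesic.

Call a finite subset of $\mathcal G$ *admissible* if:

* its members are transverse to $\mathcal A$ and miss its vertices;
* no two members share an endpoint or cross on $\mathcal A$;
* no three members are concurrent.

An admissible set stays admissible when we add almost any geodesic.

**Lemma 3.1.** *There is a constant $C$, depending only on $L_1,\dots,L_N$, with the following property. Suppose a polygon in $\mathbb H$ has sides on lifts of $L_{i_1},\dots,L_{i_s}$, with $i_1<\dots<i_s$, followed by at most four geodesic sides. Then its sides on $\mathcal A$ have total length at most $C$.*

*Proof.* Since $L_i$ is balanced, the integral of the geodesic curvature $\kappa$ over any arc of a lift is at most $\int_{L_i}|\kappa|$ in absolute value. By Gauss–Bonnet, the polygon has area at most
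$$A=(N+4)\pi+\sum_i\int_{L_i}|\kappa|.$$

Choose a short compact arc $\sigma_i\subset L_i$ that contains no multiple point and on which $\kappa\ne0$. Four geodesics cannot cover a lift of $\sigma_i$. By compactness there is $\varepsilon>0$ such that, for any four geodesics, each lift of $\sigma_i$ contains the centre of an $\varepsilon$-disc missing all four.

Shrink $\varepsilon$ so that discs centred on different lifts are disjoint. Arrange also that $\mathcal A$ meets each such disc in a single arc, cutting it into halves of area at least $\varepsilon^2$.

Suppose a side of the polygon contains a lift of $\sigma_i$ in its interior. The open half-disc on the inner side meets the image of the polygon and misses the image of its boundary. It is therefore covered by the polygon. So a side contains at most $A/\varepsilon^2$ such lifts, which bounds its length. ∎

For an admissible geodesic $\ell$, put
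$$M(\ell)=\bigoplus_{y\in\mathcal A\cap\ell}E_y^\vee,$$
where $E_y$ is the fibre of the relevant local system.

For an admissible sequence $\ell_0,\dots,\ell_j$ with $j\le3$, and $x_i\in CF(\ell_{i-1},\ell_i)$, counting polygons gives maps
$$M(\ell_0)\to M(\ell_j),\qquad y\mapsto\sum\mu(x_j,\dots,x_1,y,\delta,\dots,\delta).\tag{3}$$
By Lemma 3.1, finitely many polygons contribute for each $y$. The lift of $\delta$ satisfies the Maurer–Cartan equation, so these maps satisfy the $A_\infty$-module relations.

Write $d$ for the differential, which is the case $j=0$, and $H(\ell)$ for its cohomology. The differential moves generators a distance at most $C$. By (F1), reversing $\ell$ shifts the grading and replaces $d$ by $-d$.

If $\ell$ is an axis of $\gamma$, then $M(\ell)$ is a finitely generated free $R$-module, with $t$ acting by translation. In that case $H(\ell)=\mathcal H_\gamma(X)$ up to shift.

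### 3.2. Box ranks

A *box* is a subset $B=[a,a']\times[b,b']$ of $\mathcal G$, where the factors are disjoint counterclockwise arcs. We write $B=[\ell,\ell']$, where $\ell=(a,b)\prec\ell'=(a',b')$. The box is *admissible* if $\{\ell,\ell'\}$ is. In that case the crossing point induces a map $H(\ell)\to H(\ell')$, and we define
$$r(B)=\operatorname{rank}\big(H(\ell)\to H(\ell')\big).$$
This rank is finite. Indeed, by Lemma 3.1, the chain map kills every generator of $M(\ell)$ at distance more than $C$ from $\ell'$.

Call a subset of $\mathcal G$ *null* if it lies in the interior of an admissible box of rank zero. Let $\operatorname{Supp}X$ be the set of points that are not null. It is $\Gamma$-invariant.

**Lemma 3.2.** *Let $B$ be an admissible box.*

1. *If $B'\subset\operatorname{int}B$ is admissible, then $r(B')\le r(B)$.*
2. *The interior of $B$ contains at most $r(B)$ points of $\operatorname{Supp}X$.*
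3. *If $r(B)>0$, then $B$ meets $\operatorname{Supp}X$.*

*Proof.* Let $B=[\ell,\ell']$. Take $\ell_1,\ell_2\in\operatorname{int}B$ such that the four lines form an admissible set, and consider the composite of crossing maps
$$H(\ell_1)\to H(\ell)\to H(\ell')\to H(\ell_2).\tag{4}$$
If $\ell_1\prec\ell_2$, two applications of (P1) identify (4), up to signs, with the crossing map from $\ell_1$ to $\ell_2$. Otherwise (4) is zero. This is because the product of the three crossings is odd, while $CF(\ell_1,\ell_2)$ has no odd generator.

This proves (1) when the corners of $B$ and $B'$ form an admissible set. In general, insert a generic box between them.

For (2), take distinct points $\nu_1,\dots,\nu_n$ of $\operatorname{Supp}X\cap\operatorname{int}B$. Number them so that $\nu_i\le\nu_j$ in the weak product order implies $i\le j$. Choose small generic boxes $[\ell_i,\ell_i']$ around them. Then $\ell_i\prec\ell_j'$ implies $i\le j$.

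The maps (4) now form a triangular matrix $\bigoplus H(\ell_i)\to\bigoplus H(\ell_j')$ with nonzero diagonal entries. It has rank at least $n$, and it factors through $H(\ell)\to H(\ell')$. So $n\le r(B)$.

For (3), we first prove a subadditivity property. Let $\ell_i=(a_i,b_i)$, for $0\le i\le3$, form an admissible set with endpoints in the counterclockwise order
$$a_0,\ a_2,\ a_1,\ a_3,\ b_2,\ b_0,\ b_3,\ b_1.$$
We claim that
$$r[\ell_0,\ell_3]\le r[\ell_0,\ell_1]+r[\ell_2,\ell_3].\tag{5}$$

Let $x_i=\ell_{i-1}\cap\ell_i$. Since $\ell_0\cap\ell_2=\ell_1\cap\ell_3=\emptyset$, we have $\mu^2(x_2,x_1)=\mu^2(x_3,x_2)=0$. Apply (P2) to the arcs $[b_0,a_0]$, $[b_1,a_1]$, $[a_2,b_2]$, $[a_3,b_3]$. It shows that $\mu^3(x_3,x_2,x_1)$ is, up to sign, the crossing $\ell_0\cap\ell_3$.

Let $W$ be the chain map induced by this crossing. Let $A_i,A_{21},A_{32},A_{321}$ be the operations (3) with the indicated inputs. The module relations include
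$$dA_{21}+A_2A_1+A_{21}d=0,\qquad dA_{32}+A_3A_2+A_{32}d=0,$$
$$dA_i+A_id=0,\qquad dA_{321}+A_3A_{21}+A_{32}A_1+A_{321}d=\pm W.$$

Suppose $z$ is a homogeneous cycle with $A_1z=dz'$. Then $z''=A_{21}z-A_2z'$ is a cycle, and $\pm Wz$ is cohomologous to $A_3z''$. So on cohomology $W(\ker A_1)\subset\operatorname{im}A_3$, which gives (5).

Now suppose that both halves $[a,c]\times[b,b']$ and $[c,a']\times[b,b']$ of a box are null. Choose lines as above, with

* $a_0$ just before $a$, and $a_3$ just after $a'$;
* $a_2$ just before $c$, and $a_1$ just after $c$;
* $b_2,b_0$ just before $b$, and $b_3,b_1$ just after $b'$.

By (1), the right side of (5) vanishes. Hence the whole box is null. Exchanging the letters $a$ and $b$ gives the same conclusion for a subdivision of the second factor.

If $r(B)>0$, then $B$ is not null, by (1). Repeated bisection gives nested non-null boxes shrinking to a point of $B$. That point is not null. ∎

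### 3.3. The support consists of axes

We use the following local comparison. Let $\ell$ be an axis, $o\in\ell\setminus\mathcal A$, and $\rho>0$. If $\ell'$ is close enough to $\ell$, a small isotopy preserving $\mathcal A$ carries $\ell$ to $\ell'$ inside any prescribed ball about $o$. By Lemma 3.1, this identifies the generators of $M(\ell)$ within distance $\rho$ of $o$ with generators of $M(\ell')$, and it identifies their differentials.

**Proposition 3.3.** *Every point of $\operatorname{Supp}X$ is an axis of a closed geodesic $\gamma$ with $T_\gamma(X)\ne0$.*

*Proof.* Fix a compact fundamental domain for $\Gamma$. The geodesics meeting it form a compact subset of $\mathcal G$. By Lemma 3.2(2), finitely many of them lie in $\operatorname{Supp}X$.

If $\ell\in\operatorname{Supp}X$, infinitely many elements of $\Gamma$ carry $\ell$ into this finite set. So $\ell$ has nontrivial stabilizer, and is an axis of some $\gamma$.

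Suppose $T_\gamma(X)=0$. We show that $\ell$ is null. The complex $M(\ell)$ is finitely generated and free over the principal ideal domain $R$, and its cohomology is free. So there is an $R$-linear map $h$ with $dhd=d$. As $h$ commutes with translation, there is $C_1>C$ such that $d$ and $h$ move generators a distance less than $C_1$.

Fix $o\in\ell\setminus\mathcal A$ and put $\rho=7C_1$. Choose an admissible pair with $\ell'\prec\ell\prec\ell''$, very close to $\ell$ and crossing at a point $x$ very close to $o$. Let $Q:M(\ell')\to M(\ell'')$ be the crossing map.

A polygon counted by $Q$ has a nearly straight corner at $x$. Its two adjacent corners are within $C$ of each other, and hence within $C$ of $x$. Straightening the corner gives a bijection with the polygons counted by $d$ whose side on $\ell$ passes through $o$.

Since $x$ is odd, (F1) shows that the two signs agree when this side runs along the orientation of $\ell$, and are opposite otherwise. Under the local comparison, therefore,
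$$Q=\chi d-d\chi,$$
where $\chi$ projects onto the generators lying after $o$.

Let $z'\in M(\ell')$ be a cycle. Let $z\in M(\ell)$ correspond to its part within distance $\rho$ of $o$. Then $dz$ is supported at distance at least $6C_1$ from $o$. The chain $c=Qz'=(\chi d-d\chi)z$ is supported within $C_1$ of $o$. Since $(1-dh)d=0$,
$$(1-dh)c=(1-dh)\chi dz.$$
The left side is supported within $3C_1$ of $o$, and the right side at distance at least $4C_1$. So both vanish, and $c=d(hc)$.

By the local comparison, this equation also holds in $M(\ell'')$. Hence $r[\ell',\ell'']=0$, a contradiction. ∎

**Proposition 3.4.** *If $X\not\cong0$, then $\operatorname{Supp}X\ne\emptyset$.*

*Proof.* If every $\mathcal H_\gamma(X)$ vanished, (F2) would give $\operatorname{Hom}^*(X,(\gamma,E))=0$ for all $\gamma$ and $E$, and so $X\cong0$. Hence there is an axis $\ell$ with a cycle $z\in M(\ell)$ that is not a boundary.

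Choose $\ell'\prec\ell$ very close to the *reverse* of $\ell$, with $\{\ell',\ell\}$ admissible. The local comparison turns $z$ into a cycle $z'\in M(\ell')$. An input corner at $x=\ell'\cap\ell$ now has angle close to zero.

Consider a polygon contributing to the image of $z'$ under the crossing map. Its corner on $\ell'$ lies in the support of $z'$, and its corner on $\ell$ is within $C$ of that one. In this bounded region, $\mathcal A$ crosses the two thin sectors between $\ell'$ and $\ell$ in disjoint short arcs with no vertices.

Starting from $x$, the polygon fills a thin sector up to the first such arc that contains one of its corners. There its boundary turns along the arc and closes up. So the contributing polygons are exactly the thin triangles, one for each generator. By (F1), each has sign $+1$.

Thus $z'$ maps to $z$, and $r[\ell',\ell]>0$. Now apply Lemma 3.2(3). ∎

## 4. Proof of Theorem 4

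For every $X\in\mathcal D$, the object $X\oplus X[1]$ is isomorphic to a twisted complex. So Propositions 3.3 and 3.4 show that every nonzero $X\in\mathcal D$ has some $T_\gamma(X)\ne0$.

Put $Y=(\gamma,R/p^n)$. By Lemma 2.1, $T_\gamma(Y)\cong R/p^n$ is indecomposable, and $T_\beta(Y)=0$ for $\beta\ne\gamma$. It follows that $Y$ is indecomposable.

Now let $X$ be any indecomposable object, and choose $\gamma$ with $T_\gamma(X)\neq0$. Write $U=(\gamma,R)$. After shifting $X$, there is a morphism $f:X\to U[1]$ generating a direct summand $R/p^n$ of $\mathcal H_\gamma(X)$. Consider the triangle
$$U\xrightarrow{p^n}U\xrightarrow{\pi}Y\xrightarrow{\eta}U[1].$$

Since $p^nf=0$, we have $f=\eta f'$ for some $f':X\to Y$. Since $p^{n-1}f$ is not divisible by $p^n$, the morphism $\pi p^{n-1}f:X\to Y[1]$ is nonzero. By (F3), there is $f'':Y\to X$ with $\pi p^{n-1}ff''\ne0$.

Put $u=f'f''$. Then $p^{n-1}\eta u\ne0$, so $\eta u$ generates $T_\gamma(Y)\cong R/p^n$. Thus $u$ acts surjectively on $T_\gamma(Y)$, and is not nilpotent. The algebra $\operatorname{End}(Y)$ is finite-dimensional and local, so $u$ is invertible.

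Hence $Y$ is a summand of $X$, and $X\cong Y$. The theorem now follows from the Krull–Schmidt property and Lemma 2.1. ∎

## 5. Chains and zigzags

In this section $\mathcal C\subset\mathcal D$ is a full subcategory closed under finite sums, summands and shifts. A *$\mathcal C$-geodesic* is a closed geodesic $\gamma$ such that $(\gamma,E)\in\mathcal C$ for some $E\ne0$. Let $Z(\mathcal C)\subset\mathcal G$ be the closure of the set of axes of $\mathcal C$-geodesics.

### 5.1. Chains

A *chain* is a sequence of geodesics $\lambda_i=(a_i,b_i)$, for $0\le i\le m$ with $m\ge1$, whose endpoints are distinct and in the counterclockwise order
$$a_0,\ a_1,\ b_0,\ a_2,\ b_1,\ \dots,\ a_m,\ b_{m-1},\ b_m.$$
Thus $\lambda_{i-1}\prec\lambda_i$, and nonconsecutive members are disjoint.

**Lemma 5.1.** *Let $\lambda_0,\dots,\lambda_m$ be a chain of axes of closed geodesics $\alpha_0,\dots,\alpha_m$. Suppose that, for each $i$, the subcategory $\mathcal C$ contains $(\alpha_i,F)$ for cyclic $R$-modules $F$ of arbitrarily large dimension. Then $(a_0,b_m)\in Z(\langle\mathcal C\rangle_{m+1})$.*

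*Proof.* Take a small box $B=[\ell',\ell'']$ with $(a_0,b_m)$ in its interior. Among the $\lambda_i$, the line $\ell'$ meets only $\lambda_m$, at a point $y'$. The line $\ell''$ meets only $\lambda_0$, at a point $y''$. By (P2), there is exactly one polygon with sides $\lambda_0,\dots,\lambda_m,\ell',\ell''$.

Choose generic perturbations $L_i$ of the $\alpha_i$, oriented like the $\lambda_i$, small enough to preserve this pattern. We keep the names $\lambda_i$ for their lifts. Put $x_i=\lambda_{i-1}\cap\lambda_i$, and let $s_i$ generate the stabilizer of $\lambda_i$.

Fix a large integer $K$. Choose cyclic modules $F_i$ of dimension greater than $2K$ with $(\alpha_i,F_i)\in\mathcal C$. Identify $F_i$ with its space of flat sections over $\lambda_i$, and let $w_i$ be a generator. The vectors $s_i^jw_i$ with $|j|\le K$ are linearly independent. So there is $\xi_i\in F_i^\vee$ with
$$\xi_i(s_i^jw_i)=\delta_{j0}\qquad(|j|\le K).\tag{6}$$
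Define $\delta$ by placing the map $v\mapsto \xi_{i-1}(v)w_i$ at the image of $x_i$ in $\Sigma$.

A side of a polygon running along $\lambda_i$ from $s_i^jx_i$ to $s_i^{j'}x_{i+1}$ contributes the factor $\xi_i(s_i^{j-j'}w_i)$. Lemma 3.1 bounds $|j-j'|$ independently of the local systems. So for $K$ large, (6) forces $j=j'$ in every nonzero contribution. The same reasoning applies to a side ending at $y'$ with input $\xi_m$, and to a side starting at $y''$ when the output is evaluated on $w_0$.

Consequently, in each computation below, the sides on $\mathcal A$ of a contributing polygon lie on consecutive members of one translate of the chain. If $y'$ or $y''$ is a corner, this translate is the chain itself. There are no bigons with these corners, because the lines concerned cross only once. We obtain:

* $\delta$ satisfies the Maurer–Cartan equation, because nonconsecutive members of the chain are disjoint. It defines an object $X\in\langle\mathcal C\rangle_{m+1}$.
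* The element $z=y'\otimes\xi_m\in M(\ell')$ is a cycle, because only $\lambda_m$ meets $\ell'$.
* Let $\psi$ be the functional on $M(\ell'')$ that evaluates the coefficient of $y''$ on $w_0$. It kills boundaries, because only $\lambda_0$ meets $\ell''$.
* The crossing map $Q$ satisfies $\psi(Qz)=\pm1$, from the unique polygon above.

Hence $r(B)>0$. By Lemma 3.2(3), Proposition 3.3 and Theorem 4, the box $B$ contains an axis of a geodesic supporting a nonzero summand of $X$. Since $B$ was arbitrarily small, the lemma follows. ∎

Two crossing geodesics are the diagonals of an ideal quadrilateral. Given any side of it, they can be ordered and oriented as a chain for which $(a_0,b_1)$ is that side. We will iterate this case using the following observation.

**Lemma 5.2.** *Let $Z^0\subset Z^1\subset\cdots$ be sets of unoriented geodesics. Suppose that whenever two members of $Z^j$ cross, the four sides of their ideal quadrilateral lie in $Z^{j+1}$. Let $\nu_0,\dots,\nu_s\in Z^0$, with consecutive members crossing. Then every geodesic joining two of their endpoints lies in $Z^s$.*

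*Proof.* Induct on $s$. Let $\nu_s=(c,c')$, and let $e\notin\{c,c'\}$ be an endpoint of an earlier member. One endpoint $a$ of $\nu_{s-1}$ is separated from $e$ by $\nu_s$. Then $(e,a)\in Z^{s-1}$ crosses $\nu_s$, so $(e,c)$ and $(e,c')$ lie in $Z^s$. ∎

### 5.2. Zigzags

Let $\gamma$ be a closed geodesic of length $\tau$. Use the upper half-plane model, with an axis $\ell$ of $\gamma$ running from $0$ to $\infty$, so that $t$ acts by $z\mapsto e^\tau z$.

Write $\lambda(u,v)$ for the geodesic from $-e^u$ to $e^v$. Then $\lambda(u,v)\prec\ell$, and
$$\lambda(u,v)\prec\lambda(u',v')\iff u>u'\text{ and }v<v'.$$

A *zigzag along $\gamma$* is a sequence $(\lambda_j)_{j\in\mathbb Z}$ of geodesics of this form such that, for some $n\ge1$,
$$\lambda_{2i\pm1}\prec\lambda_{2i},\qquad\lambda_{j+2n}=t\lambda_j.$$

**Lemma 5.3.** *Let $(\lambda_j)$ be a zigzag along $\gamma$ consisting of axes of closed geodesics $\alpha_j$. Suppose that*
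$$s\lambda_{j\pm1}\cap\ell=\emptyset\quad\text{for all }j\text{ and all }s\ne1\text{ in the stabilizer of }\lambda_j.\tag{7}$$
*Then for all finite-dimensional $R$-modules $E$ and $F_0,\dots,F_{2n-1}$, with the $F_j$ nonzero,*
$$(\gamma,E)\in\Big\langle\bigoplus_{j=0}^{2n-1}(\alpha_j,F_j)\Big\rangle_2.$$

*Proof.* Let $e=\dim E$. Take small generic perturbations $L_j$ of the $\alpha_j$, oriented like the $\lambda_j$. Regard $\lambda_j$ as a lift of $L_{j\bmod 2n}$. Let
$$f:\bigoplus_{j\text{ even}}(L_j,F_j^{\oplus e})\to\bigoplus_{j\text{ odd}}(L_j,F_j^{\oplus e})$$
be any cochain supported on the images of the crossings $\lambda_j\cap\lambda_{j+1}$. It is even. It is closed, because those lines meet only once. Let $X$ be its cone.

Let $V_j\subset M(\ell)$ be the summand at the point $\lambda_j\cap\ell$. The lifts of the chosen crossings that lie on $\lambda_j$ are the points $\lambda_j\cap s\lambda_{j\pm1}$, with $s$ in the stabilizer of $\lambda_j$. By (7) and (P1), the only polygons of the differential that involve some $V_j$ are the triangles $(\lambda_{2i},\lambda_{2i\pm1},\ell)$.

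Therefore $\bigoplus_jV_j$ is a direct summand of $M(\ell)$ as a complex of $R$-modules. It has the form
$$\cdots\to V_0\leftarrow V_1\to V_2\leftarrow V_3\to\cdots.$$
Up to sign and parallel transport, each arrow is the transpose of a component of $f$. So the $2n$ arrows in one period can be prescribed arbitrarily.

Choose periodic splittings $V_j=k^e\oplus V_j'$, and let all arrows vanish on the $V_j'$. On the summands $k^e$, let one arrow in each period be a matrix $A\in GL_e(k)$, and let the others be identities. The summands $k^e$ then form a direct summand of the complex, with cohomology $R^e/(t\pm A^{\pm1})$. For suitable $A$, this is $E$.

By Theorem 4, a shift of $(\gamma,E)$ is a summand of $X$. ∎

Condition (7) holds when the $\alpha_j$ are long. Indeed, a long translation along $\lambda_j$ moves $\lambda_{j\pm1}$ into a small neighbourhood of an endpoint of $\lambda_j$, and so off $\ell$. The length required is uniform as long as the pairwise crossing triples $(\ell,\lambda_j,\lambda_{j\pm1})$ range over a compact family, up to isometry.

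**Corollary 5.4.** *If some zigzag along $\gamma$ consists of non-isolated points of $Z(\mathcal C)$, then $(\gamma,E)\in\langle\mathcal C\rangle_2$ for every $E$.*

*Proof.* A non-isolated point of $Z(\mathcal C)$ is a limit of axes of $\mathcal C$-geodesics whose lengths tend to infinity. Approximate one period of the zigzag by such axes, extend periodically, and apply Lemma 5.3. ∎

## 6. Proofs of Theorems 1 and 2

### Proof of Theorem 2

For a closed geodesic $\gamma$ of length $\tau$, put $n=\lceil\tau\rceil$ and $u_i=i\tau/n$. The geodesics
$$\lambda_{2i}=\lambda(u_i-1,u_i+1),\qquad\lambda_{2i+1}=\lambda(u_i+1,u_i-1)$$
form a zigzag along $\gamma$. They still do after any periodic perturbation changing each coordinate by at most $1/4$.

For all $\gamma$ and all such perturbations, the triples $(\ell,\lambda_j,\lambda_{j\pm1})$ lie in one compact family up to isometry. So there is a constant $\tau_0$, independent of $\gamma$, such that (7) holds whenever the perturbed lines are axes of geodesics longer than $\tau_0$.

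Closed geodesics longer than $\tau_0$ have dense union in the unit tangent bundle of $\Sigma$. By compactness, for any $\varepsilon>0$ some finite set $\alpha_1,\dots,\alpha_N$ of them has $\varepsilon$-dense union.

Each model line above is a dilate of $\lambda(-1,1)$ or $\lambda(1,-1)$. So for one sufficiently small $\varepsilon$, every model line, for every $\gamma$, is within $1/4$ in each coordinate of an axis of some $\alpha_i$.

Put $G=\bigoplus_i(\alpha_i,k)$. Lemma 5.3 shows that every $(\gamma,E)$ lies in $\langle G\rangle_2$. By Theorem 4, $\langle G\rangle_2=\mathcal D$.

The dimension is not zero, because $\mathcal D$ is Krull–Schmidt and has infinitely many indecomposable objects. ∎

### Proof of Theorem 1

We recall some standard surface topology. Call $U\subset\Sigma$ a *cluster* if it is a connected finite union of closed geodesics, other than a single simple geodesic.

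A cluster lies in a smallest geodesic domain $\Omega(U)$. This is obtained from a regular neighbourhood of $U$ by filling in discs and straightening the boundary. The domain $\Omega(U)$ is connected, the map $\pi_1U\to\pi_1\Omega(U)$ is onto, and every closed geodesic meeting $\Omega(U)$ crosses $U$.

Every nonempty connected geodesic domain has the form $\Omega(U)$. Strictly increasing sequences of such domains have bounded length.

**Step 1. If $\mathcal T$ is thick and $U$ is a cluster of $\mathcal T$-geodesics, then $\mathcal T$ contains every $(\gamma,E)$ with $\gamma\subset\Omega(U)$.**

By (2), every $\mathcal T$-geodesic carries objects of $\mathcal T$ with cyclic local systems of arbitrarily large rank. Apply Lemma 5.1 with $m=1$ and pass to limits. This shows that whenever two members of $Z(\mathcal T)$ cross, the sides of their quadrilateral lie in $Z(\mathcal T)$.

Let $\widetilde U$ be a component of the preimage of $U$. Let $\Lambda$ be the limit set of its stabilizer $\pi_1\Omega(U)$. The set $\Lambda$ is perfect, and the endpoints of the axes in $\widetilde U$ are dense in it.

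By Lemma 5.2, $Z(\mathcal T)$ contains every geodesic with both endpoints in $\Lambda$. None of these geodesics is isolated.

A closed geodesic $\gamma\subset\Omega(U)$ has an axis $\ell$ in the interior of the convex hull of $\Lambda$. Its translation $t$ preserves $\Lambda$. In the coordinates of §5.2, choose $u,v$ with $-e^u,e^v\in\Lambda$. Then
$$\lambda_0=\lambda(u,v),\qquad\lambda_1=\lambda(u+2\tau,v-\tau),\qquad\lambda_{j+2}=t\lambda_j$$
is a zigzag along $\gamma$ with all endpoints in $\Lambda$. Corollary 5.4 gives $(\gamma,E)\in\mathcal T$.

**Step 2. Every thick subcategory $\mathcal T$ has the stated form.**

Consider the maximal domains $\Omega(U)$, where $U$ ranges over clusters of $\mathcal T$-geodesics. If a $\mathcal T$-geodesic $\beta$ meets a maximal domain $\Omega(U)$, it crosses $U$. It therefore lies in $\Omega(U\cup\beta)=\Omega(U)$.

It follows that any other cluster of $\mathcal T$-geodesics lies either in $\Omega(U)$ or in the geodesic domain $\Sigma\setminus\overline{\Omega(U)}$. So distinct maximal domains are disjoint. Let $\Omega$ be their union.

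The remaining $\mathcal T$-geodesics lie outside $\Omega$ and cross no $\mathcal T$-geodesic. So they form a set $S$ of pairwise disjoint simple closed geodesics. For $c\in S$, put
$$P_c=\{p:(c,R/p)\in\mathcal T\}.$$
Step 1, the sequences (2) and Theorem 4 give $\mathcal T=\mathcal T(\Omega,S,P)$.

**Step 3. Every $\mathcal T(\Omega,S,P)$ is thick.**

A directed union of thick subcategories is thick, so we may assume that all $P_c$ are finite. Let $S'$ consist of $S$ and the components of $\overline\Omega\setminus\Omega$. Put $P_c=\emptyset$ for $c\in S'\setminus S$. Let $\mathcal N$ consist of

* the objects $(c,R/p)$ with $c\in S'$ and $p\notin P_c$;
* the objects $(\beta,E)$ with $\beta$ disjoint from $\Omega$ and from all members of $S'$.

Since $R$ has infinitely many maximal ideals, each $c\in S'$ carries a member of $\mathcal N$.

By (1), an object $(\gamma,R/p^n)$ is orthogonal to $\mathcal N$ exactly when $\gamma\subset\Omega$, or $\gamma\in S$ and $p\in P_\gamma$. By Theorem 4, $\mathcal T(\Omega,S,P)$ is therefore the orthogonal of $\mathcal N$, and so it is thick.

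**Step 4. The triple is unique.**

The closed geodesics in $\Omega$ are exactly the $\mathcal T$-geodesics that cross some $\mathcal T$-geodesic. They determine $\Omega$, and then $S$ and $P$ are determined too.

Finally, a filling set is a cluster with $\Omega(U)=\Sigma$, so it split-generates by Step 1. If a finite set does not fill, some simple closed geodesic $c$ crosses none of its members. The corresponding objects then lie in a proper thick subcategory with $\Omega=\Sigma\setminus c$. ∎

## 7. Proof of Theorem 3

Assume that $k$ is algebraically closed. We need two uniform bounds. The first controls the number of cones needed to obtain the large local systems in Lemma 5.1. The second controls the length of the chains.

The proof of the first adapts the Dehn twist arguments of [Se1, Lemma 6.4] and [BFK].

**Lemma 7.1.** *Suppose an axis of $\alpha$ crosses an axis of $\beta$, where $\alpha=\beta$ is allowed. Put $A=(\alpha,R/p)$ and $B=(\beta,R/p')$. Then $(\alpha,R/p^m)\in\langle A\oplus B\rangle_4$ for arbitrarily large $m$.*

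*Proof.* The stabilizers of the two crossing axes generate a free group of rank two. Its convex core is a one-holed torus, in which the two axes project to simple geodesics meeting once; see [Go]. By Scott's theorem [Sc], this core embeds in a finite cover of $\Sigma$.

Pull back the perturbation data to this cover. The Floer complexes between objects on the two lifted curves are then summands of the corresponding complexes on $\Sigma$, and they are closed under all $\mu^d$. This gives an $A_\infty$-functor that preserves the local systems. So we may assume that $\alpha$ and $\beta$ are simple and meet once.

Now $A$ and $B$ are spherical, and $\dim\operatorname{Hom}^*(A,B)=1$. Their twist functors $\mathsf T_A,\mathsf T_B$ are autoequivalences [ST; Se2, §5]. They fit into triangles
$$\operatorname{Hom}^*(A,X)\otimes A\to X\to\mathsf T_AX,$$
and similarly for $B$. Up to shift, $\mathsf T_A\mathsf T_BA\cong B$ and $\mathsf T_B\mathsf T_AB\cong A$.

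Hence $\Phi=\mathsf T_B\mathsf T_A^2\mathsf T_B$ sends $A$ to a shift of itself. The triangles give $[\Phi A]=-[A]$ in $K_0$, and the Euler pairing of $A$ with $B$ is nonzero. So $\Phi A\cong A[1]$.

Put $A_n=(\alpha,R/p^n)$. By (1), $\operatorname{Hom}^1(A_{n-1},A)$ is one-dimensional, and $A_n$ is the corresponding nonsplit extension. By induction, $\Phi A_n\cong A_n[1]$.

The natural morphism $A_n\to\Phi A_n$ therefore gives a triangle
$$A_n\to Y\to A_n\to A_n[1],\qquad Y\in\langle A\oplus B\rangle_4.$$
The module $\mathcal H_\alpha(A_n)=R/p^n$ is concentrated in odd degree. So $\mathcal H_\alpha(Y)$ is an extension of $R/p^n$ by itself, and has a summand $R/p^m$ with $m\ge n$. Apply Theorem 4. ∎

Let $G$ be a split-generator of $\mathcal D$, and write $Z_n=Z(\langle G\rangle_n)$. Recall that $\langle\langle G\rangle_n\rangle_m\subset\langle G\rangle_{nm}$.

By (2), every $\langle G\rangle_n$-geodesic carries a rank-one object of $\langle G\rangle_{2n}$. If two such geodesics cross, Lemma 7.1 gives cyclic local systems of arbitrarily large rank on both, within $\langle G\rangle_{8n}$. Being a chain is an open condition, so Lemma 5.1 yields
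$$\lambda_0,\dots,\lambda_m\text{ a chain in }Z_n\quad\Longrightarrow\quad(a_0,b_m)\in Z_{8(m+1)n}.\tag{8}$$

By Theorems 1 and 4, the geodesics occurring in $G$ fill. Their lifts, which we call *$G$-lines*, cut $\mathbb H$ into compact convex polygons, which we call *faces*. A *side line* of a face is a $G$-line containing one of its sides.

A face can have arbitrarily many sides. The next lemma shows that only $O(g)$ of them are needed.

**Lemma 7.2.** *Any two distinct side lines of a face either cross, or are both crossed by a member of $Z_{192g}$.*

*Proof.* Let $\Delta$ be a face. Its $\Gamma$-translates have disjoint interiors, and each translate lies on one side of each $G$-line. Each side line of $\Delta$ bounds an *outer* half-plane, the one not containing $\Delta$.

We first find at most $12g-6$ translates of $\Delta$ such that every outer half-plane contains one of them.

Move the vertices of $\Delta$ slightly inward, to obtain a convex polygon $\Delta'\subset\operatorname{int}\Delta$. For each side of $\Delta'$, grow a disc tangent to it from outside at its midpoint, until the disc touches another translate of $\Delta'$. The radii are at most the diameter of $\Sigma$. Going counterclockwise around the disc from $\Delta'$, let $s\Delta'$ be the next translate it touches. Join the two points of contact by a chord.

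If $\Delta'$ is close enough to $\Delta$, the disc lies in the union of $\Delta$ and the corresponding outer half-plane. So $s\Delta$ lies in that half-plane.

These chords and their translates do not cross. Chords of the same disc join consecutive points of contact. For two different overlapping discs, the endpoints of each chord lie outside the interior of the other disc. So the geodesic through the two intersection points of the circles weakly separates the chords.

Project to $\Sigma$ and collapse $\Delta'$ to a point. We obtain an embedded graph with one vertex. By Euler's formula, its loops represent at most $6g-3$ pairs $s^{\pm1}$ of nontrivial elements of $\Gamma$. This gives the required $12g-6$ translates.

The outer half-planes cut off arcs of $\partial\mathbb H$. No such arc contains another, and no two cover the circle. So two side lines cross exactly when their outer half-planes meet. The side lines therefore fall into at most $12g-6$ classes, each consisting of pairwise crossing lines.

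Join the two given side lines by a shortest sequence $\lambda_0,\dots,\lambda_m$ of side lines in which consecutive members cross. Nonconsecutive members are then disjoint. So each class contributes at most two members, and $m+1\le24g-12$.

For $0<i<m$, the arcs of $\lambda_{i-1}$ and $\lambda_{i+1}$ are disjoint, so they contain opposite endpoints of the arc of $\lambda_i$. Hence, with suitable orientations, the sequence or its reverse is a chain.

If $m=1$, the given lines cross. If $m=2$, the line $\lambda_1$ crosses both. If $m\ge3$, the geodesic $(a_1,b_{m-1})$ crosses both, and it lies in $Z_{192g}$ by (8). ∎

*Proof of Theorem 3.* Put $N=16^4\cdot192g$. Let $\gamma$ be any closed geodesic, and use the coordinates of §5.2.

Choose an equidistant curve very close to $\ell$ that avoids the crossings of $G$-lines. It meets exactly the $G$-lines that cross $\ell$, each once. List them in order as $\nu_j=\lambda(u_j,v_j)$, so that $\nu_{j+n}=t\nu_j$ for some $n\ge1$. Consecutive members are side lines of a common face.

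By Lemma 7.2, the lines $\nu_{j-1},\nu_j,\nu_{j+1}$ belong to a sequence of at most five members of $Z_{192g}$ in which consecutive members cross. By (8) with $m=1$, Lemma 5.2 applies to the sets $Z^i=Z_{16^i\cdot192g}$. So $Z_N$ contains the geodesics
$$\lambda_{2j}=\lambda\big(\min(u_{j-1},u_j,u_{j+1}),\ \max(v_{j-1},v_j,v_{j+1})\big),$$
$$\lambda_{2j+1}=\lambda\big(\max(u_j,u_{j+1}),\ \min(v_j,v_{j+1})\big).$$
Distinct axes share no endpoint, so $u_j\ne u_{j+1}$ and $v_j\ne v_{j+1}$. Hence $(\lambda_j)$ is a zigzag along $\gamma$.

It remains to check that no $\lambda_j$ is isolated in $Z_N$. There are two cases.

* If its endpoints belong to two different $G$-lines, it is not an axis. It is then a limit of distinct axes in $Z_N$.
* Otherwise it is a $G$-line $(a,b)$. It is crossed by another $G$-line, with an endpoint $b'$ say. Let $s\in\Gamma$ translate along $(a,b)$ towards $b$. By (8), the distinct geodesics $(a,s^ib')$ lie in $Z_{16}$, and they converge to $(a,b)$.

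Corollary 5.4 now gives $(\gamma,E)\in\langle G\rangle_{2N}$ for every $E$. By Theorem 4, $\langle G\rangle_{2N}=\mathcal D$. Since $2N<2^{25}g$, the theorem follows. ∎
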